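\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\jb}[1]{\langle #1\rangle}
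\let\Re\undefined\DeclareMathOperator{\Re}{Re}
\let\Im\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Non-uniqueness for non-integrable DNLS on the torus]{Non-uniqueness for non-integrable derivative nonlinear Schr\"odinger equations with periodic boundary condition below $H^{\frac12}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the periodic derivative nonlinear Schr\"odinger equation with an additional quintic term $\gamma|u|^4u$. It is locally well-posed in $H^{1/2}$ for every $\gamma$. In the completely integrable case $\gamma=0$, it is known to remain well-posed below $H^{1/2}$. We prove that this fails for every $\gamma\ne0$. There are arbitrarily small initial data, lying in $H^s$ for all $s<\frac12$, that give rise to two different solutions. Both solutions are H\"older continuous and are strong limits of smooth solutions. Thus $H^{1/2}$ is the exact threshold of well-posedness for every equation in the family except the integrable one.
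\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{eq}
\begin{cases}
i\partial_tu+\partial_x^2u=i\partial_x(|u|^2u)+\gamma|u|^4u,\quad (t,x)\in\R\times\T,\\
u(0,x)=u_0(x),\quad u_0\in H^s(\T),
\end{cases}
\end{equation}
where $\T=\R/2\pi\Z$ and $\gamma\in\R$. For $\gamma=0$, this is the derivative nonlinear Schr\"odinger equation (DNLS), a model for Alfv\'en waves whose complete integrability was discovered by Kaup and Newell \cite{KN}. The two nonlinear terms scale in the same way, so \eqref{eq} is $L^2$-critical for every $\gamma$. Smooth solutions conserve the mass and the energy,
\begin{align*}
M[u]&=\int|u|^2\,dx,\\
E[u]&=\int|\partial_xu|^2+\tfrac32|u|^2\Im(u\partial_x\overline u)+\bigl(\tfrac12+\tfrac\gamma3\bigr)|u|^6\,dx .
\end{align*}

The question addressed here is whether $s=\frac12$, where the perturbative theory of \eqref{eq} stops, is a limitation of the method or of the equation. Our main result is the following.

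\begin{theorem}\label{thm}
Let $\gamma\neq0$. There is a distributional solution $u$ of \eqref{eq} on $[0,1]\times\T$ with the following properties.
\begin{enumerate}
\item[(i)] There are smooth solutions of \eqref{eq} that converge to $u$ in $C([0,1];H^s\cap C^s)$ for every $0<s<\frac12$.
\item[(ii)] The datum $u(0)$ is $\pi$-periodic, but $u(t_j)$ is not $\pi$-periodic along a sequence of times $t_j\to0$.
\end{enumerate}
In particular, $u(t,x)$ and $u(t,x+\pi)$ have the same initial datum and differ on every interval $[0,T]$. Given $s<\frac12$, the norm $\sup_t\|u(t)\|_{H^s}$ can be made arbitrarily small.
\end{theorem}

We now recall what is known. Local well-posedness in $H^s$, $s\ge\frac12$, is due to Takaoka \cite{Tak99} on the line and to Herr \cite{Herr} on the torus. Their proofs apply to every $\gamma$, because the gauged equation already contains a quintic term whose coefficient plays no role. Mosincat \cite{Mos} proved that the periodic DNLS is globally well-posed in $H^{1/2}$ for mass below $4\pi$, extending the $H^1$ result of \cite{MO}. He pointed out that the method does not use integrability and applies to equations such as \eqref{eq}. He also showed that the solution map is not uniformly continuous on bounded subsets of $H^s(\T)$ for $0\le s<\frac12$; see \cite{BL} for the line. This rules out a contraction argument, but it leaves open whether the problem is well-posed.

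For $\gamma=0$, the answer turned out to be positive. Takaoka \cite{Tak16} obtained a priori bounds and weak solutions for $s>\frac{12}{25}$. Killip, Ntekoume, and Vi\c san \cite{KNV} then proved that DNLS is globally well-posed in $H^s(\T)$, $\frac16\le s<\frac12$, for mass below $4\pi$. On the line, Harrop-Griffiths, Killip, Ntekoume, and Vi\c san \cite{HKNV} reached the critical space $L^2$. The restriction on the mass was removed by Bahouri and Perelman in $H^{1/2}(\R)$ \cite{BP} and in $H^1(\T)$ \cite{BP26}. The results in \cite{KNV,HKNV,BP,BP26} all rely on the Lax pair.

One could still expect the low-regularity theory to survive the addition of $\gamma|u|^4u$. This term contains no derivative and is a smooth map on bounded functions. Moreover, the perturbative theory in Fourier--Lebesgue spaces \cite{GH,DNY} reaches almost to the scaling line without using integrability. Theorem~\ref{thm} shows that this expectation is wrong. Together with \cite{KNV}, it gives the following dichotomy.

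\begin{corollary}\label{cor}
Let $\gamma\ne0$, $s<\frac12$, and $T>0$. The solution map of \eqref{eq}, defined on smooth data, has no continuous extension from any ball centered at the origin of $H^s(\T)$ to $C([0,T];\mathcal D'(\T))$. Consequently, for $\frac16\le s<\frac12$, the problem \eqref{eq} is well-posed for small data in $H^s(\T)$ if and only if $\gamma=0$.
\end{corollary}

We are not aware of an earlier result of this type for the periodic problem \eqref{eq}. Discontinuity of the flow was recently proved by Kondo \cite{Kondo} for a different model, a system of derivative Schr\"odinger equations on the torus.

Let us describe the mechanism. A wave packet of frequency $N\gg1$ and amplitude $\alpha$ follows the focusing cubic NLS with coupling constant $\kappa=N\alpha^2$. Below $H^{1/2}$ this constant can be large while the packet is small, and then a plane wave is modulationally unstable with rate $\kappa$. Our datum contains plane waves at very sparse frequencies $N_j$, with $\kappa_j\sim(\log N_j)^2$. When the wave at level $j+1$ becomes unstable, its density develops a periodic pattern. This pattern travels too fast to affect level $j$ directly. We therefore add a small auxiliary packet, whose density carries a second pattern. The product of the two patterns travels with the wave at level $j$ and acts on it as a potential of size $\gamma N_{j+1}^{-2}$. The derivative nonlinearity contributes nothing at this order. Level $j$ amplifies this signal to unit size in a time of order $\kappa_j^{-1}\log N_{j+1}$, and these times are summable. A perturbation at arbitrarily high frequency thus reaches a fixed frequency in a bounded time.

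The idea that errors can cascade from infinitely small scales in finite time goes back to Lorenz \cite{Lorenz}. It underlies the non-uniqueness results of Christ \cite{Christ} for generalized solutions of the cubic NLS and of Coiculescu and Palasek \cite{CP} for the Navier--Stokes equations. Instability was used as a source of non-uniqueness by Vishik \cite{Vishik} and by Albritton, Bru\'e, and Colombo \cite{ABC}. Our proof also borrows four tools:
(i) Herr's gauge transformation, with the cancellations observed in \cite{GH};
(ii) the auxiliary unknown of Hayashi and Ozawa \cite{HO};
(iii) H\"older norms in time for the interaction representation, in the spirit of Gubinelli \cite{Gub}; and
(iv) the explicit breather of Akhmediev and Korneev \cite{AK}.
The main difficulty is that each level becomes uncontrollable soon after it has fired, while its influence on the next level must be computed to a precision better than $N_{j+1}^{-2}$.

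\begin{remark}
The datum misses $H^{1/2}$ only by a logarithm. It follows from \eqref{data} below that
\[
\sum_n\jb{n}^{1/2}\bigl(\log(2+|n|)\bigr)^{-2}|\widehat{u_0}(n)|<\infty .
\]
\end{remark}

\begin{remark}
No generalized notion of solution is involved. The solutions are continuous, conserve mass, and are limits of classical ones. The same datum also has a $\pi$-periodic solution with these properties, obtained by dropping the last term in \eqref{data}.
\end{remark}

The paper is organized as follows. In Section~\ref{S2}, we gauge the equation, prove multilinear estimates, and reduce Theorem~\ref{thm} to Proposition~\ref{main}, a statement about smooth solutions. Section~\ref{S3} contains a priori bounds that hold whether or not the packets are stable. Section~\ref{S4} treats the dynamics near the plane waves. In Section~\ref{S5}, we compute the effect of one level on the levels below it. Proposition~\ref{main} is proved in Section~\ref{S6}.

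\section{Notations and basic estimates}\label{S2}

We write $\cL=i\partial_t+\partial_x^2$, we let $\cN(u)$ be the right-hand side of the equation in \eqref{eq}, and $\fint$ is the average over a period. For small mass, the energy controls the $H^1$-norm. Hence, by \cite{Herr}, smooth data of small mass have global smooth solutions, which depend continuously on the data.

\subsection{Function spaces}
We use functions $f=\sum_\xi\widehat f(\xi)e^{i\xi x}$ with frequencies in $\Z$ or in $\Z-\mu$, where $0\le\mu<\frac12$. Let $\tau$ be the operator that multiplies the coefficient at $n$, or at $n-\mu$, by $(-1)^n$. We set $f^e=\frac12(f+\tau f)$ and $f^o=\frac12(f-\tau f)$. The words \emph{even} and \emph{odd} always refer to this decomposition. Thus an even function on $\T$ is a $\pi$-periodic one, and an odd function has mean zero.

We denote by $\Pi_0$ and $\Pi_-$ the projections to $|\xi|\le\frac12$ and to $\xi<0$. We put $D=-i\partial_x$, and the operators $D^{-1}$ and $\partial_x^{-1}$ vanish on the range of $\Pi_0$. On a time interval $I\subset[0,1]$ with left endpoint $t_0$, define
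\begin{gather*}
\|f\|_{A^s}=\sum_\xi\jb\xi^s|\widehat f(\xi)|,\qquad
\|f\|_{Y^s}=\sum_\xi\jb\xi^s\sup_{t\in I}|\widehat f(t,\xi)|,\\
\|f\|_{X^s}=\sum_\xi\jb\xi^s\|e^{it\xi^2}\widehat f(t,\xi)\|_{C^{1/2}(I)},\qquad
\cI f=-i\int_{t_0}^te^{i(t-t')\partial_x^2}f(t')\,dt'.
\end{gather*}
The spaces $A^s$ and $Y^s$ are algebras for $s\ge0$, and $\|\cI f\|_{X^s}\lesssim\|f\|_{Y^s}$. Unless another norm is indicated, error terms for functions of $x$ are measured in $A=A^0$.

\begin{lemma}\label{osc}
For $\Phi\in\R$, we have $\bigl\|\int_{t_0}^te^{i\Phi t'}g\,dt'\bigr\|_{C^{1/2}(I)}\lesssim\jb\Phi^{-1/2}\|g\|_{C^{1/2}(I)}$.
\end{lemma}
\begin{proof}
Let $|\Phi|\geq1$ and $\|g\|_{C^{1/2}}=1$. Split an interval of length $h$ into $O(h|\Phi|)$ full periods and a remainder. Each full period contributes $O(|\Phi|^{-3/2})$, and the remainder contributes $O(\min(h,|\Phi|^{-1}))$. The total is $O(h^{1/2}|\Phi|^{-1/2})$.
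\end{proof}

\subsection{The gauge transformation}
Let $u$ be a smooth solution. Put $m=\fint|u|^2$ and $v=e^{-i\partial_x^{-1}|u|^2}u$. As in \cite{Herr}, the local conservation of mass gives
\begin{equation}\label{herr}
\cL v=2im\,\partial_xv-iv^2\partial_x\overline v+m|v|^2v+(\gamma-\tfrac12)|v|^4v-\psi v,
\end{equation}
where $\psi=\fint\bigl(2\Im(v\partial_x\overline v)-\frac12|v|^4\bigr)+m^2$. With $\mu=m$, we set
\begin{equation}\label{gauge}
\begin{gathered}
q=e^{i\vartheta(t)-i\mu x}v,\qquad \vartheta(t)=(3\gamma-\tfrac12)\int_0^t\fint|v|^4\,dt',\\
p=\partial_xq+\tfrac i2|q|^2q .
\end{gathered}
\end{equation}
A direct computation \cite{HO} shows that if $\cL q=-iq^2\overline p+Wq$ with $W$ real, then $\cL p=ip^2\overline q+Wp+(\partial_xW)q$. Since $\fint p\overline q$ is purely imaginary, \eqref{herr} becomes
\begin{equation}\label{sys}
\begin{split}
\cL q&=-i\cT(q,p,q)+\gamma\Theta q,\\
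\cL p&=i\cT(p,q,p)+\gamma\partial_x(\Theta q)+\tfrac{i\gamma}2\Theta|q|^2q .
\end{split}
\end{equation}
Here $\Theta=|q|^4-3\fint|q|^4$ and
\[
\cT(f,g,h)=f\overline gh-f\fint\overline gh-h\fint f\overline g,\qquad \cT(f)=\cT(f,f,f).
\]
The coefficient of $\cT(f,g,h)$ at $\xi$ is the sum of $\widehat f(\xi_1)\overline{\widehat g(\xi_2)}\widehat h(\xi_3)$ over $\xi=\xi_1-\xi_2+\xi_3$ with $\xi_1,\xi_3\ne\xi$, minus the diagonal term $\xi_1=\xi_2=\xi_3=\xi$. We regard $(\Pi_0q,p)$ as the unknown and recover $q$ from
\begin{equation}\label{rel}
q=\Pi_0q-D^{-1}\bigl(ip+\tfrac12|q|^2q\bigr).
\end{equation}

\subsection{Multilinear estimates}
Fix $\delta=\frac1{100}$ and set
\[
\|p\|_{\mathcal X}=\|p\|_{X^{-\frac12-\delta}}+\|\Pi_-p\|_{X^{-\frac38}},\qquad
\|q\|_{\mathcal Y}=\|q\|_{X^{\frac12-\delta}}+\|\Pi_-q\|_{Y^{\frac58}} .
\]
A term of $\cT$ is \emph{balanced} if $|\xi|\ge100$ and $|\xi-\xi_1|,|\xi-\xi_3|\le|\xi|^{1/2}$. Let $\cB(f,g,h)$ be the sum of the balanced terms of $\cT(f,g,h)$, each multiplied by $-1/\xi_2$.

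\begin{lemma}\label{multi}
\textup{(i)} The function $D^{-1}(q_1\overline{q_2}q_3)$ is bounded in $\mathcal Y\cap Y^{\frac32-\delta}$ by $C\prod_i\|q_i\|_{\mathcal Y}$.

\textup{(ii)} Under \eqref{rel}, the system \eqref{sys} gives
\[
\cL\Pi_0q=\mathcal R_0,\qquad \cL p=\cB(p,p,p)+\mathcal R_1,
\]
where $\mathcal R_0$ and $\mathcal R_1$ are finite sums of multilinear expressions $\mathcal R$ of degree at least three in $q$, $p$, and their conjugates. For each of them, $\|\cI\mathcal R\|_{X^{-3/8+\delta}}$ is bounded by a constant times the product of the norms of the factors, taken in $\mathcal Y$ for $q$ and in $\mathcal X$ for $p$.

\textup{(iii)} $\|\cI\cB(f,g,h)\|_{X^{-3/8+\delta}}$ is bounded by a constant times the product of the $X^{-3/8}$-norms of any two factors and the $\mathcal X$-norm of the third.
\end{lemma}

\begin{proof}
All the norms are $\ell^1$ in frequency, so it suffices to compare weights pointwise. Write $n=\jb\xi$ and $n_i=\jb{\xi_i}$. For a cubic term, assume $n_1\ge n_3$. The phase is
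\[
\Phi=2(\xi-\xi_1)(\xi-\xi_3)=2(\xi_1\xi_3-\xi\xi_2).
\]
Call the term exceptional if $n_1>10\max(n,n_2)$. In that case $\xi_1$ and $\xi_3$ have comparable sizes and opposite signs. The second part of the norm in $\mathcal X$ or $\mathcal Y$ then provides an extra factor $n_1^{-1/8}$.

(i) The bound in $Y^{3/2-\delta}$ is the algebra property. For the bound in $X^{1/2-\delta}$, we use
\[
\|e^{i\Phi t}f_1f_2f_3\|_{C^{1/2}}\lesssim\prod_i\|f_i\|_{C^{1/2}}+|\Phi|^{1/2}\prod_i\sup|f_i|.
\]
We therefore need
\[
n^{-\frac12-\delta}\bigl((nn_2)^{\frac12}+(n_1n_3)^{\frac12}\bigr)\lesssim(n_1n_2n_3)^{\frac12-\delta}.
\]
The first summand satisfies this because $n_2\lesssim nn_1n_3$. The second satisfies it unless the term is exceptional. In that case the loss is at most $n_1^{2\delta}$, which the extra factor absorbs.

(ii) In the balanced terms of $i\cT(p,q,p)$, we substitute \eqref{rel}. This produces $\cB(p,p,p)$ and a term whose weight, by (i), is $n^{-\frac38+\delta}n^{1+2\delta}n^{-\frac32+\delta}\lesssim1$. For the other terms of $\cT(p,q,p)$, Lemma~\ref{osc} leaves us with
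\[
K=n^{-\frac38+\delta}(n_1n_3)^{\frac12+\delta}n_2^{-\frac12+\delta}\jb\Phi^{-\frac12}.
\]
If $n_1n_3\gg nn_2$, then $|\Phi|\sim n_1n_3$ and $K\lesssim(nn_2)^{-1/3}n_1^{2\delta}$. This is bounded unless the term is exceptional, in which case we use the extra factor. If $n_1n_3\lesssim nn_2$, then $K\lesssim\max(n,n_2)^{\frac18+4\delta}\jb\Phi^{-1/2}$. This is bounded because $\jb\Phi\gtrsim\max(n,n_2)^{1/2}$ for terms that are not balanced. In $\Pi_0\cT(q,p,q)$, we have $\jb\Phi\gtrsim n_1n_3\gtrsim n_2$, which suffices.

It remains to bound $\cI(\Theta q)$ in $X^{5/8+\delta}$, since the other terms are covered by the algebra property. We may take $n$ large. One input frequency is $\gtrsim n$. If a second one exceeds $n^{1/3}$, the weight is at most
\[
Cn^{\frac58+\delta}n^{-\frac43(\frac12-\delta)}\lesssim1 .
\]
Suppose that the other four are at most $n^{1/3}$. The terms in which the large frequency is unconjugated and equal to $\xi$ are cancelled by $3q\fint|q|^4$. All the remaining terms have a phase of size $\gtrsim n$, and Lemma~\ref{osc} applies.

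(iii) The weight is $n^{-\frac38+\delta}n^{-1}n^{\frac34}n^{\frac12+\delta}\lesssim1$.
\end{proof}

\subsection{The initial data}
Let $\eta>0$ be a small absolute constant, fixed in Section~\ref{S5}, and let $k\ge30/\eta$ be an integer. Let $\Lambda\equiv1\pmod 4$ be large in terms of $\eta$. With $N_0=0$, define for $j\ge1$
\begin{gather*}
\ell_j=\Lambda^j,\qquad h_j=\ell_j-\ell_{j-1},\qquad L_j=2^{\Lambda^j},\\
N_j=N_{j-1}+(\Lambda-1)L_j,\qquad N_{j'}=N_{j-1}+\Lambda L_j .
\end{gather*}
The integers $N_j$, $N_{j'}$, and $h_j/2$ are even, while $\ell_j$ is odd. Moreover $\ell_j\sim\log N_j$ and $\log N_{j+1}/\log N_j\to\Lambda$.

Each \emph{level} $j$ carries a main packet, with index $j$, and an auxiliary packet, with index $j'$. The letters $a,b$ range over both kinds of indices, and $\ell_{j'}=\ell_j$. We set
\begin{gather*}
\kappa_j=\ell_j^2,\qquad\kappa_{j'}=\ell_j^{-2},\qquad \alpha_a=(\kappa_a/N_a)^{1/2},\qquad \epsilon_j=N_j^{-1/20},\\
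\xi_a=N_a-\mu,\qquad (\cW_a\phi)(t,x)=\alpha_ae^{i\xi_ax-i\xi_a^2t}\phi(t,x-2\xi_at).
\end{gather*}

We use the levels $j_0\le j\le J$, where $j_0$ is large and is chosen last. Implicit constants and the exponents in $\ell_a^C$ never depend on $j_0$, on $J$, or on the level. The symbol $o(1)$ denotes a quantity that tends to zero as $j_0\to\infty$, uniformly in $J$, the level, and the time. Note that $\ell_a^C$ is smaller than any fixed positive power of $N_a$.

We prescribe the initial data through $u(0)=e^{i\partial_x^{-1}|v(0)|^2}v(0)$, where
\begin{equation}\label{data}
\begin{gathered}
v(0)=\sum_a\alpha_ae^{iN_ax}\phi_a(0,x)+N_J^{-20}\alpha_Je^{iN_Jx}(1+i)\cos(\ell_Jx),\\
\phi_j(0)=1+y_j^0,\qquad \phi_{j'}(0)=2\cos(h_jx/2).
\end{gathered}
\end{equation}
Here $y_j^0$ is even, has frequencies at most $2\ell_j$, and satisfies $\|y_j^0\|_A\le\epsilon_j^{3/2}$. The last term of $v(0)$ is the only odd one. Theorem~\ref{thm} follows from the next statement.

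\begin{proposition}\label{main}
Let $\gamma\ne0$ and let $j_0$ be large. For every $J>j_0$, one can choose the $y_j^0$ so that the smooth solution $u_J$ with data \eqref{data} has the following properties.
\begin{enumerate}
\item[(i)] For each $s<\frac12$, the norm $\sup_{0\le t\le1}\|u_J(t)\|_{A^s}$ is bounded uniformly in $J$ and is $o(1)$.
\item[(ii)] For $j_0\le j\le J$, there is a time $0\le t_j\lesssim\Lambda^{-j}$ such that $\|u_J^o(t_j)\|_A\gtrsim\alpha_j$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm} and Corollary~\ref{cor}]
By (i) and the equation, a subsequence of $(u_J)$ converges in $C([0,1];A^s)$ for all $s<\frac12$. Since $A^s\subset H^s\cap C^s$ for $0<s<\frac12$, the limit $u$ is a distributional solution. Its datum is even, because the odd term in \eqref{data} tends to zero. After a further extraction, each $t_j$ converges as $J\to\infty$, and (ii) passes to the limit. This proves the theorem. The smooth solutions $u_J$ and $\tau u_J$ have data with the same limit in $H^s$, but their limits $u$ and $\tau u$ differ on $[0,T]$. This proves the first claim of the corollary. The case $\gamma=0$ is \cite{KNV}.
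\end{proof}

\section{A priori bounds}\label{S3}

We decompose $p$ into packets and a smoother remainder. The envelope of each packet solves a weakly forced cubic NLS, so it is controlled by the conservation laws of that equation. We allow a forcing term in \eqref{sys}, because the result will also be applied to a truncated solution.

\begin{proposition}\label{apriori}
Let $q,p$ be smooth on $[0,1]\times\R$ and satisfy \eqref{rel}. Suppose that they solve \eqref{sys} with additional terms $f_0,f_1$ on the right-hand sides. Let $\phi_a(0)$ be as in \eqref{data}, for the levels from $j_0$ up to some top level, and assume that
\[
\|q(0)\|_{A^{\frac12-\delta}}+\Bigl\|p(0)-\sum_aiN_a\cW_a\phi_a(0)\Bigr\|_{A^{-\frac38}}+\|f_0\|_{Y^0}+\|f_1\|_{Y^0}=o(1).
\]
Then, on $[0,1]$, we can write $p=\sum_ap_a+r$ with $p_a=iN_a\cW_a\phi_a$, where
\begin{gather}
\|r\|_{X^{-3/8}}+\|q\|_{\mathcal Y}=o(1),\qquad\|\phi_a\|_{X^{2k}}\le\ell_a^C,\qquad\fint|\phi_j|^2\le2,\label{ap1}\\
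\cL(\phi_a-G_a)=-\kappa_a\cT(\phi_a),\qquad G_a(0)=0,\qquad\|G_a\|_{Y^0}\le N_a^{-1/9}.\label{ap2}
\end{gather}
\end{proposition}

\begin{proof}
Let $\Pi_a$ be the projection to $|\xi-\xi_a|\le B_a=\ell_a^{C_*}$, with $C_*$ to be chosen. Given $p$, we define the $p_a$ by the semilinear system
\begin{equation}\label{defpa}
\cL p_a=-N_a^{-1}\cT(p_a)+\Pi_a\cD,\qquad\cD=\cL p+\sum_bN_b^{-1}\cT(p_b).
\end{equation}
Then $\cL r=(1-\sum_a\Pi_a)\cD$. The equation in \eqref{ap2} holds with $G_a$ defined by $iN_a\cW_aG_a=\Pi_a\cI\cD$. We use a continuity argument. Fix a small $\varepsilon>0$, put $m=2k+2$, and assume that on $[0,T]$
\[
\|r\|_{X^{-3/8}}+\|q\|_{\mathcal Y}\le\varepsilon,\qquad\|G_a\|_{X^m}\le N_a^{-1/9}.
\]

\textbf{Step 1: the envelopes.} The function $\chi=\phi_a-G_a$ solves $\cL\chi=-\kappa_a\cT(\chi)$ up to an error of size $C\kappa_aN_a^{-1/9}(1+\|\chi\|_{H^m})^2$ in $H^m$. The unforced equation is the cubic NLS, up to a time-dependent phase. It conserves the mass and a polynomial functional $\int|\partial_x^m\chi|^2+\cdots$, whose remaining terms are of lower order \cite{FT}. By the Gagliardo--Nirenberg inequality, these two quantities control $\|\chi\|_{H^m}$, with constants that are polynomial in $1+\kappa_a$. As long as $\|\chi\|_{H^m}\le N_a^{c}$, with $c=c(m)>0$ small, the error changes them by $o(1)$. Hence $\|\chi\|_{H^m}\le\ell_a^C$ and $\fint|\phi_j|^2\le2$. Duhamel's formula now gives $\|\phi_a\|_{X^{2k}}\le\ell_a^C$, with $C$ independent of $C_*$.

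\textbf{Step 2: the remainder.} Let $p_a^\flat$ be the part of $p_a$ in $|\xi-\xi_a|\le\frac14N_a^{1/2}$. By Step 1,
\[
\|p_a^\flat\|_{\mathcal X}\le N_a^{-\delta/2},\qquad \|p_a-p_a^\flat\|_{X^1}\le N_a^{-2}.
\]
Write $p=\sum_ap_a^\flat+r^\sharp$. A balanced term cannot contain factors $p_a^\flat$ and $p_b^\flat$ with $a\ne b$. Furthermore,
\[
\|\cB(p_a^\flat,p_a^\flat,p_a^\flat)+N_a^{-1}\cT(p_a)\|_{Y^{-3/8}}\le N_a^{-1/3},
\]
because $1/\xi_2-1/N_a=O(N_a^{-3/2})$ on the support of $p_a^\flat$. Let $\cD_a$ be the sum of the terms of $\cB(p,p,p)$ with two factors $p_a^\flat$ and one factor $r^\sharp$. Lemma~\ref{multi} gives
\[
\Bigl\|\cI\Bigl(\cD-\sum_a\cD_a\Bigr)\Bigr\|_{X^{-3/8}}\lesssim\varepsilon^3+o(1),\qquad\|\cI\cD_a\|_{X^{-3/8}}\le\ell_a^C\varepsilon .
\]
Consider a term of $\cD_a$ with $|\xi-\xi_a|>B_a$. At least one of $\xi_1,\xi_3$ is the frequency of a packet factor, say $\xi_1$. If $|\xi_1-\xi_a|\ge B_a/2$, we gain $B_a^{-1}$ from the smoothness of $\phi_a$. Otherwise the term is not diagonal and $|\Phi|\ge B_a$, so Lemma~\ref{osc} gains $B_a^{-1/2}$. For $C_*$ large, we obtain
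\begin{equation}\label{offband}
\|(1-\Pi_a)\cI\cD_a\|_{X^{-3/8}}\le\ell_a^CB_a^{-1/2}\varepsilon\le\ell_a^{-1}\varepsilon .
\end{equation}
Thus $\|r\|_{X^{-3/8}}\lesssim\varepsilon^3+o(1)$. The same bound holds for $\Pi_0q$, by Lemma~\ref{multi}(ii), and then for $\|q\|_{\mathcal Y}$, by \eqref{rel} and Lemma~\ref{multi}(i). Finally,
\[
\|G_a\|_{X^m}\le B_a^m\ell_a^CN_a^{\frac38-\frac12}\le\tfrac12N_a^{-1/9}.
\]
This closes the argument. Since $\varepsilon$ can be taken arbitrarily small, \eqref{ap1} follows.
\end{proof}

The proposition applies to the data \eqref{data}. By \eqref{rel} and Lemma~\ref{multi}(i), it gives
\begin{equation}\label{qdec}
q=\sum_aq_a+O_{A^{5/8}}(o(1)),\qquad q_a=\cW_a\phi_a .
\end{equation}
Since $u=e^{-i\vartheta+i\mu x+i\partial_x^{-1}|q|^2}q$, this proves Proposition~\ref{main}(i) for any admissible choice of the $y_j^0$. For the auxiliary packets, \eqref{ap2} and Duhamel's formula yield
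\begin{equation}\label{aux}
\|\phi_{j'}-e^{it\partial_x^2}\phi_{j'}(0)\|_{Y^0}\lesssim\kappa_{j'} .
\end{equation}

We also need to know that, at each level, the solution is concentrated near a lattice of frequencies.

\begin{lemma}\label{lattice}
Let $j_0\le j<J$, $N=N_{j+1}$, $L=L_{j+1}$, $R=N^\eta$, and
\[
\Sigma=\{\xi:\dist(\xi,L\Z)\le R^2,\ |\xi|\le R^2L\}.
\]
For the data \eqref{data} and $0\le t\le1$, the parts of $q$, $u$, $|u|^2u$, $|u|^4u$, and $e^{i\partial_x^{-1}|u|^2}$ with frequencies outside $\Sigma$ are $O(N^{-30})$.
\end{lemma}

\begin{proof}
Consider the bounded Fourier weight
\[
\omega(\xi)=\min\Bigl\{N^{30},\Bigl(1+\frac{\dist(\xi,L\Z)}R+\frac{|\xi|}{RL}\Bigr)^k\Bigr\}.
\]
It equals $N^{30}$ outside $\Sigma$. It also satisfies $\omega(\pm\xi_1\pm\dots\pm\xi_n)\le n^k\max_i\omega(\xi_i)$, so in each multilinear estimate it can be moved onto a single factor.

Let $\Lambda$ be large. If $a$ has level at most $j+1$, then $\omega(\xi_a+n)\lesssim\jb n^k$. If $a$ has a higher level, then $\omega\le N_a^{\delta/4}$. In either case the bounds of Step 2 for the packets remain valid with the weight. So does \eqref{offband}, with the weight placed on $r^\sharp$. Indeed, for the levels up to $j+1$, we have
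\[
\omega(\xi)\lesssim\omega(\xi')\jb{n}^k\jb{n'}^k,
\]
where $\xi'$ is the frequency of $r^\sharp$ and $\xi_a+n$, $\xi_a+n'$ are those of the packets. For the higher levels, $\omega$ is constant on the frequencies involved.

Therefore $\Omega=\|\omega(D)r\|_{X^{-3/8}}+\|\omega(D)q\|_{\mathcal Y}$ satisfies $\Omega\lesssim1+o(1)\,\Omega$. Hence $\|\omega(D)q\|_A\lesssim1$. The other functions are, up to a phase and the factor $e^{i\mu x}$, convergent power series in $q$, $\overline q$, and $\partial_x^{-1}|q|^2$, so they obey the same bound.
\end{proof}

\section{Dynamics near the plane waves}\label{S4}

Write $\phi_j=e^{-i\kappa_jt}(1+y_j)$ and $\widetilde y_j=y_j-e^{i\kappa_jt}G_j$. Then \eqref{ap2} becomes
\begin{equation}\label{yeq}
\partial_t\widetilde y_j=\cM_j\widetilde y_j+H_j,\qquad
\cM_jy=i\partial_x^2y+2i\kappa_j\Bigl(\Re y-2\fint\Re y\Bigr).
\end{equation}
Here $H_j$ is $\kappa_j$ times a sum of quadratic and cubic terms in $y_j$, plus $O(\kappa_jN_j^{-1/9})$.

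The real-linear operator $\cM_j$ couples only the frequencies $\pm n$. On this block, $\cM_j^2=n^2(2\kappa_j-n^2)$ and $\|\cM_j\|\lesssim\kappa_j+n^2$. The largest eigenvalue is $\kappa_j$, attained at $n=\ell_j$, and
\begin{equation}\label{semigroup}
\begin{gathered}
\|e^{t\cM_j}\|\lesssim e^{\kappa_jt}\quad\text{on each block, for }t\ge0,\\
\cM_j\bigl[(1\pm i)\cos(\ell_jx-\theta)\bigr]=\pm\kappa_j(1\pm i)\cos(\ell_jx-\theta).
\end{gathered}
\end{equation}
We define the exit times
\[
T_j=\min\bigl\{1,\ \inf\{t\geq 0:\|y_j(t)\|_A\ge\epsilon_j\}\bigr\},\qquad S_j=\min_{j_0\le i\le j}T_i .
\]

\subsection{Choice of the even perturbations}
The first step is to prevent the even modes from triggering the instability.

\begin{lemma}\label{tune}
The $y_j^0$ can be chosen so that $\|y_j^e(t)\|_A\le\epsilon_j^{3/2}$ for $0\le t\le T_j$ and all $j_0\le j\le J$.
\end{lemma}

\begin{proof}
Let $\Pi_j^+$ be the spectral projection onto the finite-dimensional space $E_j$ spanned by the even eigenvectors of $\cM_j$ with positive eigenvalue. The positive eigenvalues are at least $1$. So $e^{-t\cM_j}\Pi_j^+$, and $e^{t\cM_j}(1-\Pi_j^+)$ restricted to even functions, have norm at most $\ell_j^C$ for $0\le t\le1$.

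Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$, and equal to $0$ on $[2,\infty)$. Put $\chi_j(t)=\chi(\|y_j(t)\|_A/\epsilon_j)$, so that $\|\chi_jH_j\|_A\lesssim\kappa_j\epsilon_j^2$. On the product of the balls of radius $\epsilon_j^{3/2}$ in the spaces $E_j$, consider the map
\[
(y_j^0)_j\mapsto\Bigl(-\int_0^1e^{-t\cM_j}\Pi_j^+\chi_jH_j\,dt\Bigr)_j .
\]
It is continuous, because the smooth solution of \eqref{eq} and the solution of \eqref{defpa} depend continuously on the data. Its $j$-th component is at most $\ell_j^C\epsilon_j^2$. By Brouwer's theorem, it has a fixed point. For this choice and $t\le T_j$, Duhamel's formula gives
\[
\widetilde y_j^e(t)=\int_0^te^{(t-t')\cM_j}(1-\Pi_j^+)H_j^e\,dt'-\int_t^1e^{(t-t')\cM_j}\Pi_j^+\chi_jH_j\,dt',
\]
which is $O(\ell_j^C\epsilon_j^2)$.
\end{proof}

This choice is in force for the rest of the paper.

\subsection{The breather}
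The Akhmediev breather \cite{AK}
\[
\Psi(\sigma,x)=i\,\frac{\cos x+i\sqrt2\sinh\sigma}{\sqrt2\cosh\sigma-\cos x}
\]
solves $i\partial_\sigma\Psi+\partial_x^2\Psi+(|\Psi|^2-1)\Psi=0$. It satisfies
\begin{gather*}
|\Psi|^2=1+2\partial_x^2\log(\sqrt2\cosh\sigma-\cos x),\\
\Psi=1+\sqrt2(1+i)e^\sigma\cos x+O(e^{2\sigma})\quad\text{as }\sigma\to-\infty.
\end{gather*}
In particular, $\fint|\Psi|^2=1$, and
\begin{equation}\label{positive}
\varrho(\sigma):=\fint|\Psi|^2e^{-ix}=2\Bigl(\sqrt2\cosh\sigma-\sqrt{2\cosh^2\sigma-1}\Bigr)>0 .
\end{equation}

Fix $C_0$ large in terms of $\Lambda$, and then $\varepsilon_*>0$ small in terms of $C_0$. We say that level $j$ \emph{fires} if $T_j\le3\kappa_j^{-1}\log N_{j+1}$ and, for some $\epsilon'>0$ and $\theta_j\in\R$,
\begin{equation}\label{fire}
\|y_j(T_j)-\epsilon'(1+i)\cos(\ell_jx-\theta_j)\|_A\le\varepsilon_*\epsilon_j .
\end{equation}

\begin{lemma}\label{excursion}
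If level $j$ fires, then there is a time $t_j\le4\kappa_j^{-1}\log N_{j+1}$, with $e^{\kappa_j(T_j-t_j)}\sim\epsilon_j$, such that
\[
\|1+y_j(t)-\Psi(\sigma,\ell_jx-\theta_j)\|_A\le C(C_0)\,\varepsilon_*e^\sigma,\qquad\sigma=\kappa_j(t-t_j),
\]
whenever $t\ge T_j$ and $\sigma\le C_0$.
\end{lemma}

\begin{proof}
We have $\epsilon'\sim\epsilon_j$. Define $t_j$ by $\sqrt2\,e^{\kappa_j(T_j-t_j)}=\epsilon'$. The function $e^{-i\kappa_jt}\Psi(\sigma,\ell_jx-\theta_j)$ solves \eqref{ap2} with $G_j=0$. Let $d=\|1+\widetilde y_j-\Psi\|_A$. Since $\|\Psi-1\|_A\lesssim e^\sigma$, we deduce from \eqref{yeq} and \eqref{semigroup} that, while $d\le1$,
\[
e^{-\sigma}d(\sigma)\lesssim\varepsilon_*+N_j^{-1/9}\epsilon_j^{-1}+\int^\sigma(e^{\sigma'}+d)\,e^{-\sigma'}d\;d\sigma' ,
\]
where the integral starts at $\kappa_j(T_j-t_j)$. Gronwall's inequality and a continuity argument conclude the proof.
\end{proof}

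\subsection{The equation for the odd part}
Let $(q,p)$ be as in Proposition~\ref{apriori}, with top level $j$. Linearize \eqref{sys} and \eqref{rel} at $(1-\lambda)(q,p)+\lambda\tau(q,p)$, and average over $\lambda\in[0,1]$. By Lemma~\ref{multi}(i), the linearized form of \eqref{rel} can be solved for the variation of $q$. This gives a real-linear equation $\partial_tZ=\mathcal A(t)Z$ for the variation $Z=(Z_0,Z_1)$ of $(\Pi_0q,p)$. The operator $\mathcal A$ commutes with $\tau$. The odd part of $(\Pi_0q,p)$ solves this equation exactly, apart from the odd part of the forcing.

We use the norm $\|Z\|=\|Z_0\|_A+\|Z_1\|_{A^{-3/8}}$. For $i\le j$, we call the set $|\xi-\xi_i|\le N_i^{1/4}$ the $i$-th block. We define the envelope $\cP_iZ$ by requiring that $Z_1=iN_i\cW_i(e^{-i\kappa_it}\cP_iZ)$ on this block, and that $\cP_iZ$ have no other frequencies. Then $\|\cP_iZ\|_A\lesssim N_i^{-1/8}\|Z\|$.

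\begin{proposition}\label{linear}
Assume that $\|\phi_i-e^{-i\kappa_it}\|_A\le2\epsilon_i$ on $[0,T]$ for $j_0\le i\le j$. Then the propagator $\cU$ of $\mathcal A$ satisfies, for $0\le t'\le t\le T$,
\begin{gather}
\|\cU(t,t')Z\|\le\ell_j^Ce^{\kappa_j(t-t')}\|Z\|,\label{lin1}\\
\|\cP_j\cU(t,t')Z-e^{(t-t')\cM_j}\cP_jZ\|_A\le N_j^{-\frac18-\frac\delta2}e^{\kappa_j(t-t')}\|Z\|.\label{lin2}
\end{gather}
\end{proposition}

\begin{proof}
Write the equation as $\cL Z=\mathcal KZ+\mathcal E_1Z+\mathcal E_2Z$. On the $i$-th block, $\mathcal K$ is the linearization of $-N_i^{-1}\cT$ at the plane wave $iN_i\cW_i(e^{-i\kappa_it})$, and $\mathcal K$ vanishes off the blocks. The operator $\mathcal E_2$ collects the terms of $\cB$ with two factors $p_{i'}^\flat$. Its output avoids the blocks, and its norm on $Y^{-3/8}$ is $O(\kappa_{j_0'})=o(1)$ by \eqref{aux}. We claim that
\begin{equation}\label{E1}
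\|\cI\mathcal E_1Z\|_{X^{-3/8+\delta}}\le o(1)\|Z\|_{X^{-3/8}} .
\end{equation}
By Lemma~\ref{multi}, we only need to examine the terms of $\cB$ with two factors $p_i^\flat$. Our hypothesis and \eqref{ap1} give $\|\phi_i-e^{-i\kappa_it}\|_{Y^0}\le\epsilon_i^{1/2}$. Replacing both factors by the plane wave, and $1/\xi_2$ by $1/N_i$, therefore costs $\ell_i^C\epsilon_i^{1/2}\ll N_i^{-2\delta}$. Off the block, the resulting term has $\xi_1=\xi_3=\xi_i$ and $|\Phi|=2|\xi-\xi_i|^2\geq N_i^{1/2}$, so Lemma~\ref{osc} gains $N_i^{-1/4}$. This proves \eqref{E1}.

We work on the interval $[t',T]$ and write $\widetilde f(t)=e^{-\kappa_j(t-t')}f(t)$. The multilinear estimates are unchanged when one factor carries this weight. In the interaction representation, $\widetilde{\cI g}$ is the difference between $\cI\widetilde g$ and its convolution in time with $\kappa_je^{-\kappa_jt}\mathbf 1_{t>0}$. Hence $\|\widetilde{\cI g}\|_{X^s}\le2\|\cI\widetilde g\|_{X^s}$.

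Let $Z^g$ solve $\cL Z^g=\mathcal KZ^g+g$ with zero data. Off the blocks, $Z^g=\cI g$. On the $i$-th block, $Z^g-\cI g$ solves the same equation with source $\mathcal K\cI g$. By \eqref{semigroup} and $\kappa_i\le\kappa_j$, we get $\|\widetilde{Z^g}\|_{X^s}\le\ell_i^C\|\cI\widetilde g\|_{X^s}$ there. The gain $N_i^{-\delta}$ in \eqref{E1} absorbs the factor $\ell_i^C$.

Thus the full equation is solved by a Neumann series in the norm $\|\widetilde Z\|_{X^{-3/8}}$. Its first term is the solution of $\cL Z=\mathcal KZ$, whose norm is at most $\ell_j^C$ times that of the datum. On the $j$-th block, the other terms have the additional factor $\ell_j^CN_j^{-\delta}$. This gives \eqref{lin1} and \eqref{lin2}.
\end{proof}

\section{The effective equation for the low frequencies}\label{S5}

Fix $j_0\le j<J$, and let $N$, $L$, $R$, and $\Sigma$ be as in Lemma~\ref{lattice}. In this section $a=j+1$, $b=(j+1)'$, and $\kappa=\kappa_j$. We write $f\lessapprox g$, or $f=\tO(g)$, if the size of $f$ is at most $CR^cg$ with an absolute constant $c$. Only finitely many exponents $c$ occur, and we fix $\eta$ so that $R^c\le N^{1/100}$ for all of them. For $\Lambda$ and $j_0$ large, both $N_{j'}$ and $\ell_a^C$ are less than $R$.

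\subsection{Separation of scales}
Let $V$ be the part of $u$ with $|\xi|\le R^2$, and let $w$ be the part with frequencies in the rest of $\Sigma$. Then $u=V+w+O(N^{-30})$, and the frequencies of $w$ satisfy $N\lesssim|\xi|\lessapprox N$.

We have $u=Eq$, where $E=e^{-i\vartheta+i\mu x+i\partial_x^{-1}|u|^2}$. This factor is bounded in $A^1$, so its part with $|\xi|\geq L/4$ is $O(N^{-1})$. By \eqref{qdec} and Lemma~\ref{lattice},
\begin{equation}\label{w}
w=E(q_a+q_b)+O(N^{-5/8}),\qquad w=\tO(N^{-1/2}),\qquad\Pi_-w=O(N^{-5/8}).
\end{equation}
Let $\Pi_{\rm lo}$ be the projection to $|\xi|\le L/4$, and let $\Pi_{\rm hi}=1-\Pi_{\rm lo}$. A product $w^2$ has low frequency only if one of the factors has negative frequency. Hence
\begin{equation}\label{ww}
\Pi_{\rm lo}(w^2)=\tO(N^{-9/8}),
\end{equation}
and the same holds when bounded multipliers act on the factors.

By Lemma~\ref{lattice},
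\begin{equation}\label{Vw}
\cL V=\cN(V)+F,\qquad\partial_tw=-iD^2w+iD\cC-i\gamma\cQ+O(N^{-20}).
\end{equation}
Here $\cC$ and $\cQ$ are the projections by $\Pi_{\rm hi}$ of $|V+w|^2(V+w)$ and $|V+w|^4(V+w)$, and
\[
F=\Pi_{\rm lo}\,\cN(V+w)-\cN(V)+O(N^{-20}).
\]
Every term of $\cC$ and $\cQ$ contains a factor $w$ or $\overline w$. Apart from the error, every term of $F$ contains at least two. In particular $F=\tO(N^{-1})$, and the frequencies of $F$ are at most $5R^2$.

We record the regularity of $V$ in time. We have $\partial_tV=V'+O(N^{-20})$, where $V'=i\partial_x^2V-i\Pi_{\rm lo}\,\cN(V+w)$, and
\begin{equation}\label{Vtt}
V'=\tO(1),\qquad\partial_tV'=\tO(N^{7/8}).
\end{equation}
Indeed, a time derivative of $w$ costs $\tO(N^2)$. This suffices for the terms with $w^2$ or $\overline w^2$, by \eqref{ww}, and for the terms of degree at least three in $w$. In $\Pi_{\rm lo}|w|^2$, the leading terms cancel and the derivative costs only $\tO(N)$.

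\subsection{Averaging}
Fix $t\le1$, and put $\Gamma(t')=e^{\kappa(t-t')}$ for $0\le t'\le t$. A \emph{test function} is an odd trigonometric polynomial $g(t',x)$ of degree $\tO(1)$ such that
\[
g=\tO(\Gamma),\quad \partial_{t'}g=g'+\tO(N^{-10}\Gamma),\quad g'=\tO(\Gamma),\quad\partial_{t'}g'=\tO(N^{7/8}\Gamma),
\]
for some odd $g'$ of degree $\tO(1)$. By \eqref{Vtt}, this class is preserved by $\partial_x^{\pm1}$ and by multiplication by $V^e$ or $\overline{V^e}$. Define the real, odd potential
\begin{equation}\label{pot}
\cV(t,x)=12\alpha_a^2\alpha_b^2\sum_{n\text{ odd}}\widehat{|\phi_a|^2}(t,n\Lambda)\,\widehat{|\phi_b|^2}\bigl(t,n(1-\Lambda)\bigr)\,e^{in(x-2\xi_jt)} .
\end{equation}

\begin{lemma}\label{average}
For every test function $g$,
\[
\int_0^t\!\fint gF\,dt'=\gamma\int_0^t\!\fint g\,\cV V^e\,dt'+\tO(\mathcal E),
\]
where
\[
\mathcal E=N^{-2}+N^{-\frac{17}8}e^{\kappa t}+N^{-1}\int_0^t\Gamma\|V^o\|_A\,dt' .
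\]
\end{lemma}

\begin{proof}
For two functions of $t'$, write $f_1\equiv f_2$ if their integrals over $[0,t]$ differ by $\tO(\mathcal E)$. In any term of size $\tO(N^{-1}\Gamma)$, we may replace $V$ by $V^e$. The coefficients that arise below are then odd. The terms of $F$ of degree five in $w$ are $\tO(N^{-5/2})$ and can be dropped. We treat the other degrees in turn.

\textbf{Step 1: degree three.} We claim that $\fint g\,w_1w_2w_3\equiv0$ when each $w_i$ is $w$ or $\overline w$. The three frequencies are $n_iL+O(R^2)$ with $0<|n_i|\le R^2$. Up to conjugation, there are two cases. Either no factor is conjugated, or exactly one is and $n_1+n_2=n_3$. The phase is then $(n_1^2+n_2^2+n_3^2)L^2$ or $-2n_1n_2L^2$, up to $\tO(L)$. In both cases it has size $\gtrsim N^2$. Since $\cL w=\tO(N^{1/2})$, one integration by parts in time bounds the integral by $\tO(N^{-5/2}e^{\kappa t})$.

\textbf{Step 2: degree two.} Let $I_m[G]=\fint G\,\overline w\,D^{-m}w$. We must show that $I_0[g]\equiv0$ and $\fint gw^2\equiv0$; the term with $\overline w^2$ follows by conjugation. By \eqref{Vw}, up to a negligible error,
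\begin{equation}\label{Im}
\begin{split}
\frac{d}{dt'}I_{m+1}[G]={}&2I_m[\partial_xG]+I_{m+1}[\partial_{t'}G-i\partial_x^2G]\\
&+i\fint G\bigl(\overline wD^{-m}\cC-\overline\cC D^{-m}w\bigr)+K_m,
\end{split}
\end{equation}
where
\[
K_m=-\fint(\partial_xG)\,\overline\cC D^{-m-1}w+i\gamma\fint G\bigl(\overline\cQ D^{-m-1}w-\overline wD^{-m-1}\cQ\bigr).
\]
We will use the fact that commuting $D^{-1}$ with a polynomial in $V$, $\overline V$, and $G$ gains an extra factor $\tO(N^{-1})$.

First, we show that
\begin{equation}\label{I1}
I_1[g_1]\equiv0
\end{equation}
whenever $g_1$ is odd of degree $\tO(1)$, $g_1=\tO(\Gamma)$, and $\partial_{t'}g_1=\tO(N^{7/8}\Gamma)$. Use \eqref{Im} with $m=1$ and $G=\partial_x^{-1}g_1$. The boundary terms, $K_1$, and the $I_2$ term on the right are $\tO(N^{-17/8}\Gamma)$. In the remaining integral, the part $2|V|^2w$ of $\cC$ yields a commutator of size $\tO(N^{-3}\Gamma)$. The part $V^2\overline w$ yields $\tO(N^{-17/8}\Gamma)$, by \eqref{ww}. The parts of higher degree yield $\tO(N^{-5/2}\Gamma)$. This proves \eqref{I1}.

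Next, \eqref{Vw} and \eqref{ww} give
\[
\frac d{dt'}\fint g\,wD^{-2}w=-2i\fint gw^2-2iI_1[gV^2]+\tO(N^{-17/8}\Gamma).
\]
The boundary terms are $\tO(N^{-3}\Gamma)$. By \eqref{I1}, it follows that $\fint gw^2\equiv0$.

Finally, use \eqref{Im} with $m=0$ and $G=\partial_x^{-1}g$. The boundary term at time $t$ is $\tO(N^{-2})$. The one at time $0$ is negligible, because $G$ is odd and $w(0)$ is even up to $O(N^{-20})$. Up to $\tO(N^{-17/8}\Gamma)$, the term $K_0$ is $I_1$ of a linear combination of $|V|^2\partial_xG$ and $|V|^4G$. So \eqref{I1} disposes of $K_0$ and of the $I_1$ term on the right. What remains is
\begin{align*}
i\fint G(\overline w\cC-\overline\cC w)&=-2\fint G\,|V+w|^2\Im(\overline wV)\\
&=-2\fint G\bigl(\Im(\overline w^2V^2)+|w|^2\Im(\overline wV)\bigr).
\end{align*}
The term of degree four has cancelled exactly, and the two terms that are left have already been treated. Hence $I_0[g]\equiv0$.

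\textbf{Step 3: degree four.} Only the quintic nonlinearity contributes, through
\[
\gamma\,\Pi_{\rm lo}\bigl(3|w|^4V+2|w|^2w^2\overline V\bigr).
\]
By \eqref{w}, we can replace $w$ by $E(q_a+q_b)$ with an error $\tO(N^{-17/8})$. The second summand then has high frequency, up to a negligible error. Since $|E|=1$, the first one becomes
\[
3\gamma V^e\bigl(|q_a|^4+|q_b|^4+4|q_a|^2|q_b|^2\bigr).
\]
The densities $|q_a|^2$ and $|q_b|^2$ travel with the velocities $2\xi_a$ and $2\xi_b$, and
\[
\xi_a=\xi_j+(\Lambda-1)L,\qquad\xi_b=\xi_j+\Lambda L .
\]
Thus the terms of the last expression in parentheses have the form
\[
c_{n_1n_2}(t')\,e^{i(n_1+n_2)(x-2\xi_jt')}\,e^{-2iL((\Lambda-1)n_1+\Lambda n_2)t'},
\]
where $n_2=0$ for $|q_a|^4$ and $n_1=0$ for $|q_b|^4$. By \eqref{ap1}, the coefficients, multiplied by $e^{-2i(n_1+n_2)\xi_jt'}$, are summable in $C^{1/2}$ with sum $\tO(N^{-2})$. If $(\Lambda-1)n_1+\Lambda n_2\ne0$, Lemma~\ref{osc} gains $N^{-1/2}$. Otherwise $(n_1,n_2)=n(\Lambda,1-\Lambda)$ with $n=n_1+n_2$. Only odd $n$ contribute, because $gV^e$ is odd. These terms sum to $\gamma\cV V^e$.
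\end{proof}

\subsection{Response of the lower levels}
Let $(Q,P)$ be defined from $V$ by the formulas for $v$, $\vartheta$, $q$, and $p$ in Section~\ref{S2}. We keep the value $\mu=\fint|u|^2$ in the factor $e^{-i\mu x}$. Write $(\Pi_0Q,P)=\mathcal G(V)$, and let $Z$ be its odd part.

For each fixed $m$, the functions $Q$ and $P$ are $\tO(1)$ in $A^m$. Their parts with $|\xi|>R^3$ are negligible, as one sees by expanding the exponential. By \eqref{w}, they differ from $q$ and $p$ by $\tO(N^{-1/2})$ on $|\xi|\le R^3$. Inverting the gauge gives $\|V^o\|_A\lesssim\|Z\|$.

The identity \eqref{herr} holds for $V$ with $m=\fint|V|^2=\mu+\tO(N^{-1})$ and with an additional term that is linear in $F$. Therefore $(Q,P)$ solves \eqref{sys} with a forcing of size $\tO(N^{-1})$. This forcing consists of the linearized gauge map applied to $F$, and of $m-\mu$ times an expression in $Q$ that commutes with $\tau$. So Proposition~\ref{apriori} applies to $(Q,P)$, with top level $j$.

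Comparing the decompositions of $P$ and $p$ near $\xi_i$, we see that their envelopes differ by $O(N_i^{-1/8})$ for $i\le j$. Hence Proposition~\ref{linear} applies to $(Q,P)$ on $[0,S_j]$. From now on, $\mathcal A$ and $\cU$ refer to $(Q,P)$. By Lemma~\ref{tune}, we also have
\begin{equation}\label{yZ}
y_i=\cP_iZ+O(\epsilon_i^{3/2})\quad\text{on }[0,S_j],\qquad j_0\le i\le j .
\end{equation}

\begin{proposition}\label{response}
Let $f=-i\gamma\bigl(\Pi_0(\cV Q),\ \cV P+(\partial_x\cV)Q\bigr)$. For $0\le t\le S_j$,
\begin{equation}\label{duh}
Z(t)=\int_0^t\cU(t,t')f(t')\,dt'+\tO\bigl(N^{-2}+N^{-\frac{17}8}e^{\kappa t}\bigr),
\end{equation}
where the error is measured in $\|\cdot\|$. In particular, $\|Z(t)\|\lessapprox N^{-2}e^{\kappa t}$, and
\begin{equation}\label{lower}
S_j\ge\kappa_j^{-1}\log N_{j+1}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal G'$ be the derivative of $\mathcal G$ at $V^e$, with the phase $\vartheta$ held fixed. It preserves parity, so
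\[
\partial_tZ=\mathcal AZ+\mathcal G'[-iF^o]+\tO(N^{-1}\|Z\|),\qquad Z(0)=\tO(N^{-20}).
\]
Consider the real or the imaginary part of one Fourier coefficient of $\cU(t,t')\mathcal G'[-iF^o]$, at a frequency $|\xi|\le R^3$. It can be written as $\Re\fint g(t')F$, where $g$ is odd and has degree at most $5R^2$.

We check that $g$ is a test function. The bound $g=\tO(\Gamma)$ is \eqref{lin1}. On smooth functions, we have $\partial_{t'}\cU(t,t')=-\cU(t,t')\mathcal A(t')$. The operators $\mathcal A$ and $\partial_{t'}\mathcal A$ lose a fixed number of derivatives and have coefficients of size $\tO(1)$. The required bounds on the time derivatives of $\mathcal G'$ follow from \eqref{Vtt}.

By Lemma~\ref{average}, we may replace $F^o$ by $\gamma\cV V^e$, whose frequencies above $5R^2$ are negligible by \eqref{ap1}. Since $\cV$ is real, the variation $-i\gamma\cV V^e$ does not change $|V^e|^2$ to first order. Hence
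\[
\mathcal G'[-i\gamma\cV V^e]=f+\tO(N^{-2}\|Z\|).
\]
We now sum over the $\tO(1)$ frequencies $|\xi|\le R^3$. The higher frequencies of $Z$ are negligible. So are those of the integral in \eqref{duh}, as we explain next.

The proof of Proposition~\ref{linear} also gives \eqref{lin1} with the additional weight $\min\{N^{3},(1+|\xi|/R^2)^{k}\}$. This weight can be moved onto a single factor, as in Lemma~\ref{lattice}. It is bounded on the blocks, and the coefficients $Q,P$ are small in the weighted norms. Since $f=\tO(N^{-2})$ in the weighted norm, the frequencies $|\xi|>R^3$ of the integral contribute $\tO(N^{-5}e^{\kappa t})$.

We obtain \eqref{duh} with the additional error $\tO\bigl(N^{-1}\int_0^t\Gamma\|Z\|\,dt'\bigr)$. Gronwall's inequality gives $\|Z(t)\|\lessapprox N^{-2}e^{\kappa t}$, and the additional error is then absorbed.

If $t\le S_j$ and $t\le\kappa^{-1}\log N$, then $\|Z(t)\|\le N^{-1/2}$. By \eqref{yZ}, we have $\|y_i(t)\|_A\le\frac12\epsilon_i$ for all $i\le j$. This proves \eqref{lower}.
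\end{proof}

\section{Proof of Proposition~\ref{main}}\label{S6}

Part (i) was proved in Section~\ref{S3}. For part (ii), we show by downward induction that every level fires. For $\Lambda$ large and $j>j_0$, the bound \eqref{lower} at level $j-1$ gives
\begin{equation}\label{order}
3\kappa_j^{-1}\log N_{j+1}<\kappa_{j-1}^{-1}\log N_j\le S_{j-1}.
\end{equation}
Also $3\kappa_j^{-1}\log N_{j+1}\lesssim\Lambda^{-j}$ is small for every $j\geq j_0$. So it suffices to prove that $S_j\le3\kappa_j^{-1}\log N_{j+1}$ and that \eqref{fire} holds at time $S_j$. Indeed, \eqref{order} then forces $T_j=S_j$.

\textbf{The top level.} Apply Proposition~\ref{linear} to $(q,p)$ itself on $[0,S_J]$, and let $Z$ be the odd part of $(\Pi_0q,p)$. By \eqref{data},
\[
\cP_JZ(0)=N_J^{-20}\bigl((1+i)\cos(\ell_Jx)+o(1)\bigr),\qquad\|Z(0)\|\lesssim\ell_JN_J^{\frac18-20}.
\]
By \eqref{semigroup}, \eqref{lin2}, and Lemma~\ref{tune},
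\[
y_J(t)=N_J^{-20}e^{\kappa_Jt}\bigl((1+i)\cos(\ell_Jx)+o(1)\bigr)+O(\epsilon_J^{3/2})\quad\text{on }[0,S_J].
\]
Hence $S_J\le21\kappa_J^{-1}\log N_J$, and level $J$ fires.

\textbf{The inductive step.} Suppose that level $j+1$ fires, and use the notation of Section~\ref{S5}. Put
\[
\beta(t)=\widehat{|\phi_a|^2}(t,\ell_a),\qquad\beta_*(t)=\sup_{n\text{ odd}}\bigl|\widehat{|\phi_a|^2}(t,n)\bigr|,\qquad
\nu=\kappa_a^{-1}e^{-\kappa t_a}.
\]
By Lemma~\ref{excursion}, we have $\kappa t_a\le5\Lambda^{-1}\log N$. So $\nu\ge R^{-1}$ when $\Lambda$ is large.

Let $\sigma=\kappa_a(t-t_a)$, so that $e^{-\kappa t}\,dt=\nu e^{-\sigma/\Lambda^2}d\sigma$. We have three pieces of information.
\begin{itemize}
\item For $t\le T_a$, we have $\beta_*\lesssim\epsilon_a$, and $\epsilon_a=o(1)\nu$.
\item For $t\ge T_a$ and $\sigma\le C_0$, Lemma~\ref{excursion} gives $\beta_*\lesssim e^\sigma$ and
\[
|\beta-e^{-i\theta_a}\varrho(\sigma)|\le C(C_0)\,\varepsilon_*e^\sigma .
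\]
\item At all times, $\beta_*\le\fint|\phi_a|^2\le2$.
\end{itemize}
The last bound is all that we know about level $j+1$ once $\sigma>C_0$. These late times contribute at most $2\Lambda^2e^{-C_0/\Lambda^2}\nu$ to $\int e^{-\kappa t}\beta_*\,dt$. We take $C_0$ large and then $\varepsilon_*$ small. By the positivity \eqref{positive}, the integral $\mathcal J(t)=\int_0^te^{-\kappa t'}\beta\,dt'$ satisfies
\begin{equation}\label{signal}
|\mathcal J(t)|\gtrsim\nu\quad\text{for }t\ge t_a+C_0\kappa_a^{-1},\qquad\int_0^1e^{-\kappa t'}\beta_*\,dt'\lesssim\nu .
\end{equation}

We now evaluate the source $f$ of Proposition~\ref{response}. By \eqref{aux},
\[
|\phi_b|^2=2+2\cos(h_{j+1}x)+O(\kappa_b).
\]
Since $\ell_a=\Lambda\ell_j$ and $h_{j+1}=(\Lambda-1)\ell_j$, the terms $n=\pm\ell_j$ dominate in \eqref{pot}:
\[
\cV(t,x+2\xi_jt)=12\alpha_a^2\alpha_b^2\bigl(2\Re(\beta e^{i\ell_jx})+o(1)\beta_*\bigr).
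\]
Let $c_*=12\gamma\alpha_a^2\alpha_b^2$. Since $\gamma\ne0$, we have $|c_*|\sim N^{-2}$. On $[0,S_j]$, the $j$-th packet of $P$ is within $2\epsilon_j$ of the plane wave. Together with \eqref{ap1}, this gives
\[
\cP_jf=-ic_*\bigl(2\Re(\beta e^{i\ell_jx})+o(1)\beta_*\bigr),\qquad\|f\|\le\ell_j^CN_j^{1/8}|c_*|\beta_* .
\]
We write $-2i=-(1+i)+(1-i)$, and we use \eqref{semigroup}, \eqref{lin2}, \eqref{duh}, and \eqref{signal}. The result is
\[
\cP_jZ(t)=-c_*e^{\kappa t}\Bigl((1+i)\Re\bigl(\mathcal J(t)e^{i\ell_jx}\bigr)+o(1)\nu\Bigr)+\tO\bigl(N^{-2}+N^{-\frac{17}8}e^{\kappa t}\bigr).
\]
Now let $\kappa^{-1}\log N\le t\le S_j$. This range is not empty, by \eqref{lower}. In it, the lower bound in \eqref{signal} applies, and the last error is $o(1)|c_*|\nu e^{\kappa t}$. By \eqref{yZ},
\[
y_j(t)=-c_*e^{\kappa t}\Bigl((1+i)\Re\bigl(\mathcal J(t)e^{i\ell_jx}\bigr)+o(1)|\mathcal J(t)|\Bigr)+O(\epsilon_j^{3/2}).
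\]
The main term has size $\gtrsim R^{-1}N^{-2}e^{\kappa t}$, while $\|y_j\|_A\le\epsilon_j$ up to time $S_j$. Hence $S_j<3\kappa^{-1}\log N$. At $t=S_j=T_j$, the same formula gives \eqref{fire}, with the error $o(1)\epsilon_j\le\varepsilon_*\epsilon_j$. So level $j$ fires, and the induction is complete.

\textbf{Conclusion.} Let $t_j\lesssim\Lambda^{-j}$ be the times given by Lemma~\ref{excursion}. Since $\ell_j$ is odd, the odd part of $\Psi(0,\ell_jx-\theta_j)$ has a fixed nonzero norm in $A$. As $\varepsilon_*$ is small, $\|\phi_j^o(t_j)\|_A\gtrsim1$. By \eqref{qdec}, we get $\|q^o(t_j)\|_A\gtrsim\alpha_j$. The gauge transformation commutes with $\tau$ and is Lipschitz on bounded subsets of $A$, so $\|u_J^o(t_j)\|_A\gtrsim\alpha_j$. This completes the proof of Proposition~\ref{main}. \qed

\end{document}
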